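\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\A}{\mathcal A}
\newcommand{\N}{\mathcal N}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\ep}{\epsilon}
\newcommand{\Law}{\operatorname{Law}}
\newcommand{\dep}{\operatorname{dep}}

\begin{document}

\title{Distinct periods of three-dimensional Reeb flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a Reeb flow on a closed 3-manifold with topological entropy $h>0$ we study the number $\N(L)$ of distinct periods not exceeding $L$. Without any genericity or hyperbolicity assumption we prove that $\N(L)\geq e^{(7h/18-o(1))L}$ as $L\to\infty$, and that $\N(L)\geq e^{(2h/5-o(1))L}$ along a sequence. This applies to the closed geodesics of every closed surface. Arithmetic surfaces show that the constants cannot exceed $1/2$. We also prove that a finite alphabet of dimension $\delta$ produces at least $X^{2\delta/(1+\delta)-o(1)}$ distinct continuants up to $X$. The proofs rest on an entropy estimate for non-integrable sums at exponentially small scales and on a comparison of three closed orbits whose periods are exponentially close up to constants.
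\end{abstract}

\maketitle

\section{Introduction}

Let $\alpha$ be a $C^\infty$ contact form on a 3-manifold $V$, and let $\varphi_t$ be its Reeb flow. The main examples are the geodesic flows of Riemannian and Finsler surfaces. Denote by $\N(L)\leq\infty$ the number of \emph{distinct} real numbers $\ell\leq L$ which occur as the minimal period of a closed orbit, and set
$$\underline g=\liminf_{L\to\infty}\frac{\ln\N(L)}{L},\qquad \overline g=\limsup_{L\to\infty}\frac{\ln\N(L)}{L}.$$
If $V$ is closed and the topological entropy $h$ is positive, there are at least $e^{(h-o(1))L}$ closed orbits of period at most $L$ (see \cite{K1}, \cite{LS}). This gives no information on $\N(L)$, because exponentially many orbits may have the same period. On a compact hyperbolic surface defined by a quaternion algebra over $\mathbb Q$ the traces are integers, so $\N(L)=O(e^{L/2})$, while $h=1$. For the suspension of a hyperbolic toral automorphism with constant roof, which is not a Reeb flow, $\N(L)$ grows only linearly.

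The problem considered here is how much of the entropy of a Reeb flow must survive in its set of periods. We show that a fixed proportion always does.

\begin{thm}\label{t1}
Let $V$ be closed and let $\varphi_t$ have topological entropy $h>0$. Then
$$\underline g\geq\frac{7}{18}\,h,\qquad \overline g\geq\frac25\,h.$$
\end{thm}

Every Riemannian metric of area $A$ on a closed orientable surface of genus $\gamma\geq2$ satisfies $h^2\geq4\pi(\gamma-1)/A$ (see \cite{K2}). Hence we have the following

\begin{cor}
For every such metric the set of lengths of primitive closed geodesics satisfies
$$\underline g\geq\frac7{18}\sqrt{\frac{4\pi(\gamma-1)}{A}},\qquad \overline g\geq\frac25\sqrt{\frac{4\pi(\gamma-1)}{A}}.$$
\end{cor}

When the expansion is large compared with the entropy, nearly all of the entropy survives.

\begin{thm}\label{t2}
Let $\Lambda$ be a hyperbolic basic set of $\varphi_t$ with entropy $h>0$, where $V$ need not be compact. Assume that the positive Lyapunov exponent of every ergodic measure on $\Lambda$ is at least $\chi>0$, and set $d=\min\{1,h/\chi\}$. Then, counting only the orbits in $\Lambda$, we have
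$$\underline g\geq\frac{h}{1+2d}\,\max\Bigl\{1,\frac{5+2d}{6}\Bigr\},\qquad \overline g\geq\frac{3+d}{3+7d}\,h.$$
\end{thm}

For a non-elementary convex cocompact hyperbolic surface with critical exponent $\delta$ one takes $h=d=\delta$. The trivial upper bound is $\overline g\leq\delta$, so both estimates are asymptotically sharp as $\delta\to0$.

The method also applies to continued fractions. For a word $w$ in the positive integers let $\langle w\rangle$ be its \emph{continuant}, the denominator of $[0;w]$. Given a finite set $\mathcal B$ of at least two positive integers, let $\delta$ be the Hausdorff dimension of the set of irrationals in $(0,1)$ with all partial quotients in $\mathcal B$.

\begin{thm}\label{t3}
For every $\ep>0$ and all large $X$, the continuants of words over $\mathcal B$ take at least $X^{2\delta/(1+\delta)-\ep}$ distinct values in $[1,X]$.
\end{thm}

For $\mathcal B=\{1,2\}$ the exponent is larger than $0.693$.

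\medskip

In constant curvature the size of $\N(L)$ is the subject of the conjectures of Sarnak \cite{Sa} and Schmutz \cite{Sc}, according to which arithmetic surfaces are characterised by the sparseness of their lengths. Hao \cite{Ha} proved Schmutz's conjecture for surfaces with cusps and obtained large length sets for many compact ones. Bogachev \cite{Bg} recently proved the positive trace gap conjecture. Exponential multiplicities also occur on non-arithmetic surfaces \cite{BCDT}. On any compact hyperbolic surface, three suitable traces $\operatorname{tr}(\gamma\gamma_i)$ determine a group element $\gamma$ up to two choices, and this gives $\underline g\geq1/3$.

In variable negative curvature, the estimates of Dolgopyat \cite{D} lead to the prime orbit theorem with exponential error of Pollicott and Sharp \cite{PoS}. See \cite{St} for contact flows on basic sets and \cite{PeS} for periods in exponentially shrinking intervals. These results imply $\underline g>0$, with a constant that depends on the flow in an unspecified way. We do not know of an earlier universal lower bound for $\underline g/h$ among Reeb flows. Our constants exceed the value $1/3$ given by the trace argument.

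For continuants, Bourgain and Kontorovich \cite{BK} proved the lower bound $X^{\delta}$ for every alphabet, and $X^{\delta+(2\delta-1)(1-\delta)/(5-\delta)-\ep}$ when $\delta>1/2$. Theorem \ref{t3} improves both. When $\delta$ is close to $1$, the circle method gives much more (see \cite{BK}, \cite{FK}). For $\delta\leq1/2$ we know of no previous power gain over $X^\delta$.

\medskip

The proof of Theorem \ref{t1} has two parts. We code a horseshoe by a full shift and consider the action $R(W)$ of the homoclinic orbit given by a random word $W$ of length $N$. The first part shows that $R(W)$ has maximal entropy down to an explicit exponentially small scale. Changing one distant letter of $W$ translates the law of $R(W)$ by an amount which depends on an earlier letter. If $R(W)$ does not reveal that earlier letter, its law must be almost invariant under a small translation, and so it is locally uniform.

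In the second part we close up $W$ in three ways, inserting long powers of a fixed letter. The three periods together determine $W$, which alone would give the constant $1/3$. However, each of them also determines the leading digits of $R(W)$. This information is counted three times, and removing the repetition gives the gain.

Several ingredients have a history. The decomposition of entropy into scales, and the principle that a measure whose entropy is stable under convolution is locally uniform, come from Hochman and Shmerkin \cite{HS} and Hochman \cite{Ho}. We need only an elementary case of this principle, and we prove it. Our condition (NI) is a two-sided form of Dolgopyat's non-integrability condition. Its relation to symplectic area is classical \cite{KB}. Orbits which stay for a long time near a hyperbolic periodic orbit are a standard tool in length spectrum rigidity (see \cite{BDKL}).

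\medskip

Section 2 contains the definitions and the symbolic model, whose construction is deferred to the Appendix. The entropy estimate is proved in Section 3 and the three periods are studied in Section 4. Theorems \ref{t1} and \ref{t2} are deduced in Section 5, and Theorem \ref{t3} in Section 6.

\medskip

We do not obtain the optimal exponents. It is natural to expect that Theorem \ref{t1} holds with the constant $1/2$ and Theorem \ref{t3} with the exponent $\min\{2\delta,1\}$. Neither statement is proved here.

\section{Definitions and the symbolic model}

\subsection{Horseshoes}
By a \emph{horseshoe} we mean the following data:
\begin{itemize}
\item a smooth disc $D\subset V$ transversal to the flow;
\item a local diffeomorphism $P(z)=\varphi_{\tau(z)}(z)$ of $D$, with $\tau$ smooth and positive;
\item a compact locally maximal hyperbolic set $\Lambda_0$ of $P$, on which $P$ is topologically conjugate to a full shift.
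\end{itemize}
Its entropy is the topological entropy of $\varphi_t$ on the union of the orbits through $\Lambda_0$. This flow is a bounded-to-one factor of the suspension of $P|_{\Lambda_0}$ with roof $\tau$, so the two have the same entropy. We use the following known result.

\begin{thm}\label{kat}
$(a)$ A $C^\infty$ flow without fixed points on a closed $3$-manifold, with topological entropy $h>0$, has horseshoes of entropy arbitrarily close to $h$.

$(b)$ A hyperbolic basic set of entropy $h>0$ of a smooth three-dimensional flow contains horseshoes of entropy arbitrarily close to $h$.
\end{thm}

Part $(a)$ is the version for flows of Katok's theorem \cite{K1}. See \cite{LY}, \cite{LS}, and \cite[Theorem 4]{Me} for a horseshoe over a single section. Part $(b)$ is a standard consequence of Bowen's coding \cite{Bo}, obtained by keeping the long loops through a fixed interior cylinder.

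\subsection{Non-integrable functions on words}
Let $\A$ be an alphabet with $M\geq2$ letters, and let $|J|$ denote the length of a word $J$. Words may be empty. Constants denoted by $C$ and $c$ are positive and may change from line to line.

\begin{defn}
Let $d>0$. A \emph{gauge of exponent $d$} is a positive function $\lambda$ on finite words such that $\lambda(\emptyset)=1$ and
\begin{equation}\label{gauge}
C^{-1}\lambda(J)\lambda(J')\leq\lambda(JJ')\leq C\lambda(J)\lambda(J'),\qquad \lambda(J)\leq CM^{-|J|/d}.
\end{equation}
\end{defn}

For a real function $R$ defined on a set of words, put
$$[p,p'|J|q,q']=R(pJq)-R(p'Jq)-R(pJq')+R(p'Jq').$$
We consider the following condition, in which the four words are assumed to lie in the domain of $R$.

\medskip
\noindent{\sc (NI):} {\it We always have $|[p,p'|J|q,q']|\leq C\lambda(J)$. If $p,p'$ end with different letters and $q,q'$ begin with different letters, then also $|[p,p'|J|q,q']|\geq C^{-1}\lambda(J)$.}
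\medskip

\subsection{The symbolic model}
Let $\sigma$ be the shift on $\A^\Z$ and let $r$ be a H\"older function on $\A^\Z$. For a non-empty word $w$, let $\overline w$ be the corresponding periodic sequence and set
$$\ell(w)=\sum_{i=0}^{|w|-1}r(\sigma^i\overline w).$$
For left-infinite sequences $\xi,\xi'$ and right-infinite sequences $y,y'$, the \emph{temporal distance} is
$$\Delta(\xi,\xi';y,y')=\sum_{i\in\Z}\bigl[r(\sigma^i(\xi.y))-r(\sigma^i(\xi'.y))-r(\sigma^i(\xi.y'))+r(\sigma^i(\xi'.y'))\bigr].$$
The series converges uniformly, so $\Delta$ is continuous.

\begin{prop}\label{model}
Consider a horseshoe of a Reeb flow with entropy $h>0$, and let $\chi$ be the positive Lyapunov exponent of its measure of maximal entropy. Let $0<h_0<h$ and $d>h/\chi$. Then there exist an alphabet $\A$ with $M\geq2$ letters, a number $T>0$ with $\ln M\geq h_0T$, a H\"older function $r:\A^\Z\to(0,T]$ and a gauge $\lambda$ of exponent $d$ with the following properties.

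$(i)$ Each $\ell(w)$ is a period, possibly not minimal, of a closed orbit in the horseshoe.

$(ii)$ We always have $|\Delta(\xi J,\xi'J;y,y')|\leq C\lambda(J)$. If $\xi,\xi'$ end with different letters and $y,y'$ begin with different letters, then $|\Delta(\xi J,\xi'J;y,y')|\geq C^{-1}\lambda(J)$.
\end{prop}

The proof is given in the Appendix. By Ruelle's inequality $h\leq\chi$, so every $d>1$ is admissible.

\subsection{The homoclinic action}\label{hom}
In the setting of Proposition \ref{model}, fix two distinct letters $a,b$. For a finite word $w$ define
$$R(w)=\sum_{i\in\Z}\bigl[r(\sigma^i(a^{-\infty}.\,wa^{\infty}))-r(\overline a)\bigr].$$
The series converges absolutely, and its value does not depend on the position of the origin. Hence $R(\emptyset)=0$, $R(a^iwa^j)=R(w)$, and
\begin{equation}\label{RD}
[p,p'|J|q,q']=\Delta(a^{-\infty}pJ,\,a^{-\infty}p'J;\,qa^\infty,\,q'a^\infty).
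\end{equation}
Thus $R$ satisfies (NI) on the set of all finite words. Since $r$ is H\"older, we also have
\begin{equation}\label{lR}
\ell(w)=|w|\,r(\overline a)+\lim_{m\to\infty}\frac{R(w^m)}{m}.
\end{equation}

\section{Entropy at exponentially small scales}

Shannon entropy $H$ and mutual information $I$ are taken to base $M$. The word $W=W_1\dots W_N$ is uniformly distributed on $\A^N$.

\begin{prop}\label{ent}
Let $\lambda$ be a gauge of exponent $d$. For each $N$ let $R:\A^N\to\R$ satisfy {\rm(NI)} with a constant independent of $N$. Then for every $\eta>0$, all large $N$ and all integers $0\leq n\leq N/(1+d)$, we have
$$H\bigl(\lfloor M^nR(W)\rfloor\bigr)\geq n-\eta N.$$
\end{prop}

Let $\theta$ be uniform on $[0,1)$ and independent of $W$. For integers $j\geq0$ and $0\leq m\leq N$ put
$$Y_j=\lfloor M^j(R(W)+\theta)\rfloor,\qquad \F_m=(W_{m+1},\dots,W_N,\theta),$$
$$G(m,j)=H(Y_j\,|\,\F_m),\qquad e(m,j)=H(W_m\,|\,Y_j,\F_m)\quad(m\geq1).$$
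Since $Y_j$ is a function of $Y_{j+1}$, the function $e(m,j)\in[0,1]$ is non-increasing in $j$. Moreover,
\begin{equation}\label{dm}
G(m,j)-G(m-1,j)=I(W_m;Y_j\,|\,\F_m)=1-e(m,j),
\end{equation}
\begin{equation}\label{dj}
G(m,j+k)-G(m,j)=H(Y_{j+k}\,|\,Y_j,\F_m)\in[0,k].
\end{equation}
The main step compares these two increments.

\begin{lem}\label{loc}
For every $\eta>0$ there exist integers $k,E_0\geq1$, independent of $N$, such that for each $1\leq m\leq N$ the inequality
\begin{equation}\label{key}
G(m,j+k)-G(m,j)\geq k\,(e(m,j)-3\eta)
\end{equation}
holds for all but at most $E_0$ of the integers $0\leq j\leq(N-m)/d$.
\end{lem}

\begin{proof}
We will choose a large $k$, then a large integer $s$ and a small $\ep>0$. In this proof $C$, $c$ and the constants in $O(\cdot)$ depend only on $M$, $\lambda$ and the constant in (NI). We write $\|\cdot\|$ for the total variation norm and $\tau_t$ for translation by $t$.

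\medskip
{\bf Step 1.} {\it The admissible scales.}
Let $\kappa=\kappa(s)$ be a large integer, specified in Step 2. Let $B$ be the word formed by the last $\min\{\kappa,m\}$ letters of $W_1\dots W_m$. The function $i(j)=I(B;Y_j\,|\,\F_m)$ is non-decreasing and takes values in $[0,\kappa]$. Therefore
\begin{equation}\label{flat}
i(j+k+s)-i(j-s)\leq\ep
\end{equation}
for all but at most $\kappa(k+2s)/\ep$ integers $j\geq s$.

By \eqref{gauge}, after discarding a bounded number of further values of $j\leq(N-m)/d$, we may assume that $m<N$ and that $\lambda(J)\leq M^{-j-k}$ for every word $J$ of length $N-m-1$. The total number $E_0$ of discarded values does not depend on $m$ or $N$. Fix one of the remaining values $j\geq s$.

\medskip
{\bf Step 2.} {\it Changing one letter.}
For $f\in\A^{N-m}$ let $J$ be the shortest prefix of $f$ with $\lambda(J)\leq M^{-j-k}$. It is a proper prefix, and by minimality $\lambda(J)\geq cM^{-j-k}$. Let $f^*$ be obtained from $f$ by replacing the letter following $J$ by its successor in a fixed cyclic order on $\A$. The prefix $J$ is unchanged, so $f\mapsto f^*$ is a bijection of $\A^{N-m}$.

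Write a word of length $m$ as $p\beta$, where $\beta$ is a value of $B$. Fix reference words $p_0,\beta_0$, and define $c_0(f)$ and $c_f(\beta)$ by
$$R(p_0\beta f^*)-R(p_0\beta f)=c_0(f)+c_f(\beta),\qquad c_f(\beta_0)=0.$$
By (NI) with middle word $J$ we have $|c_f(\beta)|\leq CM^{-j-k}$, and
$$|c_f(\beta)-c_f(\beta')|\geq cM^{-j-k}\quad\text{if $\beta,\beta'$ end with different letters.}$$
Now apply (NI) with middle word $\beta J$. If $\kappa$ is large enough in terms of $s$, then for all $p$
\begin{equation}\label{shift}
\bigl|R(p\beta f^*)-R(p\beta f)-c_0(f)-c_f(\beta)\bigr|\leq M^{-j-k-s}.
\end{equation}
When $m\leq\kappa$, the word $p$ is empty and the left-hand side vanishes.

Let $F=W_{m+1}\dots W_N$ and $W^*=W_1\dots W_mF^*$. Put
$$Y^*_l=\lfloor M^l(R(W^*)+\theta-c_0(F))\rfloor,\qquad \theta^*=\theta-c_0(F)\bmod1.$$
The pair $(W^*,\theta^*)$ has the same law as $(W,\theta)$ and gives the same block $B$. Also, $(F^*,\theta^*)$ and $(F,\theta)$ determine each other. Consequently $I(B;Y_l^*\,|\,\F_m)=i(l)$ for all $l\geq0$. Set
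$$X=Y_{j-s},\qquad X^*=Y^*_{j-s},\qquad Z=Y_{j+k+s},\qquad Z^*=Y^*_{j+k+s},$$
and $t(\beta)=\lfloor M^{j+k+s}c_F(\beta)\rfloor$. Since $\theta$ is uniform, \eqref{shift} gives
\begin{equation}\label{close}
\PP(X\neq X^*)\leq CM^{-s},\qquad Z^*=Z+t(B)+O(1).
\end{equation}
For large $s$, if $\beta,\beta'$ end with different letters, then
\begin{equation}\label{tsize}
cM^s\leq|t(\beta)-t(\beta')|\leq CM^s.
\end{equation}

\medskip
{\bf Step 3.} {\it Almost invariance under a translation.}
Let $\G=(\F_m,X)$ and $\G^*=(\F_m,X^*)$. For an integer-valued random variable $A$ define
$$\dep(A\,|\,\G)=\E\,\bigl\|\Law(A\,|\,B,\G)-\Law(A\,|\,\G)\bigr\|.$$
This is the distance between the joint law $\mu(\beta,g,x)$ of $(B,\G,A)$ and the law $\mu(\beta,g)\mu(x|g)$. For two joint laws $\mu,\mu'$, the $\mu$-average over $g$ of $\|\mu(\cdot|g)-\mu'(\cdot|g)\|$ is at most $2\|\mu-\mu'\|$. Hence $\dep$ is a $4$-Lipschitz function of the joint law.

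By \eqref{flat}, both $I(B;Z\,|\,\G)$ and $I(B;Z^*\,|\,\G^*)$ are at most $\ep$. Let $U$ be uniform on $\{0,\dots,M^s-1\}$ and independent of $(W,\theta)$. Adding $U$ does not increase $\dep$, so Pinsker's inequality gives
$$\dep(Z+U\,|\,\G)\leq C\sqrt\ep,\qquad \dep(Z^*+U\,|\,\G^*)\leq C\sqrt\ep.$$
By \eqref{close}, the laws of $(B,\G^*,Z^*+U)$ and $(B,\G,Z+t(B)+U)$ are at distance $O(M^{-s})$. Thus, with $\ep_1=C(\sqrt\ep+M^{-s})$,
$$\dep(Z+U\,|\,\G)\leq\ep_1,\qquad \dep(Z+t(B)+U\,|\,\G)\leq\ep_1.$$

Let $\nu$ and $\nu'$ be the conditional laws of $Z+U$ and $Z+t(B)+U$ given $\G$. The function $t(\cdot)$ is determined by $\G$, so the last two inequalities imply $\E\|\tau_{t(B)}\nu-\nu'\|\leq2\ep_1$. If $B'$ is a conditionally independent copy of $B$ given $\G$, it follows that
\begin{equation}\label{inv}
\E\,\|\tau_{t(B)-t(B')}\nu-\nu\|\leq4\ep_1.
\end{equation}

Let $\Omega$ be the event, determined by $\G$, that the conditional law of $W_m$ given $\G$ has entropy greater than $\eta$. Since $X$ is a function of $Y_j$,
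\begin{equation}\label{om}
e(m,j)\leq H(W_m\,|\,\G)\leq\eta+\PP(\Omega).
\end{equation}
On $\Omega$, the conditional probability that $B$ and $B'$ end with different letters is at least some $c_\eta>0$ depending only on $\eta$ and $M$. By \eqref{tsize} and \eqref{inv}, we can therefore choose on $\Omega$ an integer $t\in[cM^s,CM^s]$, depending only on $\G$, such that
\begin{equation}\label{rho}
\rho=\|\tau_t\nu-\nu\|\quad\text{satisfies}\quad\E(\rho\,\mathbf 1_\Omega)\leq4\ep_1/c_\eta.
\end{equation}

\medskip
{\bf Step 4.} {\it From invariance to entropy.}
For a finitely supported probability measure $\mu$ on $\Z$, let $\mathbf h(\mu)\in[0,k]$ be the conditional entropy of $\lfloor x/M^s\rfloor$ given $\lfloor x/M^{s+k}\rfloor$, where $x$ has law $\mu$. This function has three elementary properties.
\begin{itemize}
\item It is concave.
\item It changes by $O(1)$ when $U$ is added to $x$, since each of the two integer parts changes by $0$ or $1$.
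\item It satisfies $|\mathbf h(\mu)-\mathbf h(\mu')|\leq k\|\mu-\mu'\|+1$. To see this, write $\mu$ and $\mu'$ as mixtures with the common component $\min\{\mu,\mu'\}$, and condition on the component.
\end{itemize}

Work on $\Omega$. Let $U'$ be independent and uniform on $\{0,\dots,M^k-1\}$, and let $\nu''$ be the convolution of $\nu$ with the law of $tU'$. Then $\|\nu''-\nu\|\leq M^k\rho$. The measure $\nu''$ is a mixture of translates of the law of $U+tU'$. Each translate gives mass $O(M^{-k})$ to every interval of length $M^s$, and is supported in an interval of length $O(M^{s+k})$. By concavity $\mathbf h(\nu'')\geq k-O(1)$. Hence
$$\mathbf h(\Law(Z\,|\,\G))\geq k-O(1)-kM^k\rho\quad\text{on }\Omega.$$
The expectation of the left-hand side over the whole space is $H(Y_{j+k}\,|\,Y_j,\F_m)$. By \eqref{dj}, \eqref{om} and \eqref{rho} we obtain
$$G(m,j+k)-G(m,j)\geq k\,(e(m,j)-\eta)-O(1)-4kM^k\ep_1/c_\eta.$$
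Choose $k$ so that the term $O(1)$ is at most $\eta k$. Then choose $s$ and $\ep$ so that $4M^k\ep_1\leq\eta c_\eta$. This proves \eqref{key}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{ent}]
The entropy in question is non-decreasing in $n$, and $\eta$ is arbitrary. So it suffices to prove the bound $n-O(\eta N)$ for $n\leq(1-\eta)N/(1+d)$, with $0<\eta<1/3$. Take $k,E_0$ from Lemma \ref{loc}. We may also assume that $k$ divides $n$.

For an integer $0\leq v\leq\sqrt N$, consider the path through the points
$$(m,j)=(lk,\,v+lk),\qquad 0\leq l\leq n/k.$$
For large $N$ we have $n+\sqrt N\leq(N-n)/d$, so the path stays in the range of Lemma \ref{loc}. Call the step from $(m,j)$ to $(m+k,j+k)$ \emph{good} if \eqref{key} holds at $(m',j)$ for every $m<m'\leq m+k$.

For a good step, choose $m'$ in this range for which $e=e(m',j)$ is largest. Move from $(m,j)$ to $(m',j)$, then to $(m',j+k)$, and then to $(m+k,j+k)$. By \eqref{dm} and the monotonicity of $e(\cdot,\cdot)$ in $j$, each of the $k$ unit moves in the first variable increases $G$ by at least $1-e$. Together with \eqref{key} this gives
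$$G(m+k,j+k)-G(m,j)\geq k(1-e)+k(e-3\eta)=k(1-3\eta).$$
The other steps do not decrease $G$.

There are at most $NE_0$ exceptional pairs $(m',j)$, and each affects at most one step of one path. Hence for some $v$ at most $E_0\sqrt N$ steps are not good, and
$$G(n,n+v)\geq(1-3\eta)n-kE_0\sqrt N.$$
Finally, given $\theta$ and $\lfloor M^nR(W)\rfloor$, there are at most two possible values of $Y_n$. Using \eqref{dj} we get
$$H(\lfloor M^nR(W)\rfloor)\geq G(n,n)-1\geq G(n,n+v)-\sqrt N-1,$$
which completes the proof.
\end{proof}

\section{Three periods attached to a word}

We return to the model of Proposition \ref{model} and the function $R$ of Section \ref{hom}. Let $K\geq1$ and $k_1\geq k_2\geq1$ be integers. For $W\in\A^N$ put $u=bWb$ and
$$\ell_1(W)=\ell(ua^{k_1}),\qquad \ell_2(W)=\ell(ua^{k_1+K}),\qquad \ell_3(W)=\ell(ua^{k_2}ba^{k_2+K}).$$
In this section the constants are independent of $N$, $K$, $k_1$ and $k_2$.

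\begin{lem}\label{share}
There are numbers $A_1,A_2,A_3$, independent of $W$, such that
$$|\ell_i(W)-R(u)-A_i|\leq CM^{-k_1/d}\quad(i=1,2),\qquad |\ell_3(W)-R(u)-A_3|\leq CM^{-k_2/d}.$$
\end{lem}

\begin{proof}
For any words $w,w'$ we have
$$R(wa^kw')-R(w)-R(w')=[w,\emptyset|a^k|w',\emptyset]=O(M^{-k/d}).$$
By induction on $m$,
$$R\bigl((ua^k)^m\bigr)=mR(u)+O(mM^{-k/d}),$$
$$R\bigl((ua^{k_2}ba^{k_2+K})^m\bigr)=m\bigl(R(u)+R(b)\bigr)+O(mM^{-k_2/d}).$$
Now apply \eqref{lR}.
\end{proof}

\begin{lem}\label{inj}
There exists $K$ such that, for all large $N$ and all $k_1\geq k_2\geq1$, the map $W\mapsto(\ell_1(W),\ell_2(W),\ell_3(W))$ is injective on $\A^N$.
\end{lem}

\begin{proof}
Let $u=bWb$ and $u'=bW'b$ with $W\neq W'$. Let $u_-$ be their longest common prefix and $u_+$ their longest common suffix, and put $x_\pm=\lambda(u_\pm)$.

For two words $q,q'$ we first expand
$$S(q,q')=\ell(uq)-\ell(u'q)-\ell(uq')+\ell(u'q').$$
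For $0\leq i,j\leq m$ let $w_{ij}$ be the word obtained from $(uq)^m$ by replacing the first $i$ copies of $u$ by $u'$ and the first $j$ copies of $q$ by $q'$. Put
$$D_{ij}=R(w_{ij})-R(w_{i-1,j})-R(w_{i,j-1})+R(w_{i-1,j-1}).$$
By \eqref{lR} and telescoping, $S(q,q')=\lim_m m^{-1}\sum_{i,j=1}^mD_{ij}$.

The four words in $D_{ij}$ differ only in the $i$-th copy of $u$ and the $j$-th copy of $q$. So $D_{ij}$ is, up to a sign, an expression of the form \eqref{RD}. By (NI) it decays exponentially in $|i-j|$, uniformly in $m$. By the continuity of $\Delta$, for fixed $l$ the number $D_{i,i+l}$ tends to a limit $\Delta_l$ as $i\to\infty$ and $m-i\to\infty$. Dominated convergence gives
$$S(q,q')=\sum_{l\in\Z}\Delta_l.$$

Let $q_-$ be a common prefix and $q_+$ a common suffix of $q,q'$. For $l\geq0$, the middle word in $D_{i,i+l}$ can be taken to be $u_+Jq_-$, where $J$ contains $l$ copies of $u$ or $u'$. For $l\leq-1$ it can be taken to be $q_+Ju_-$, where $J$ contains $|l|-1$ such copies. In the cases $l=0$ and $l=-1$ the word $J$ is empty. By (NI) and \eqref{gauge},
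\begin{equation}\label{right}
|\Delta_0|\leq Cx_+\lambda(q_-),\qquad \sum_{l\geq1}|\Delta_l|\leq CM^{-N/d}x_+\lambda(q_-),
\end{equation}
\begin{equation}\label{left}
|\Delta_{-1}|\leq Cx_-\lambda(q_+),\qquad \sum_{l\leq-2}|\Delta_l|\leq CM^{-N/d}x_-\lambda(q_+).
\end{equation}

Now suppose that $\ell_i(W)=\ell_i(W')$ for $i=1,2,3$.

\medskip
{\bf Case 1.} Take $q=a^{k_1}$, $q'=a^{k_1+K}$ and $q_\pm=a^{k_1}$. Then $S(q,q')=0$. In $D_{i,i-1}$ the letter preceding $q_+$ is $b$ when $q$ is used and $a$ when $q'$ is used. The letters following $u_-$ in $u$ and $u'$ are also different. So the lower bound in (NI) gives $|\Delta_{-1}|\geq cx_-\lambda(a^{k_1})$. Comparing with \eqref{right} and \eqref{left}, we get for large $N$
$$x_-\leq Cx_+.$$

{\bf Case 2.} Take $q=a^{k_2}ba^{k_2+K}$, $q'=a^{k_1+K}$, $q_-=a^{k_2}$ and $q_+=a^{k_2+K}$. Again $S(q,q')=0$. The letter following $q_-$ is $b$ in $q$ and $a$ in $q'$, and the letters preceding $u_+$ are different. Hence $|\Delta_0|\geq cx_+\lambda(a^{k_2})$. Since $\lambda(q_+)\leq CM^{-K/d}\lambda(a^{k_2})$, we get for large $N$
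$$x_+\leq CM^{-K/d}x_-.$$

For large $K$ these two inequalities are incompatible.
\end{proof}

\section{Growth of $\N(L)$}

Fix a horseshoe, numbers $h_0,d$ and a model as in Proposition \ref{model}. Fix $K$ as in Lemma \ref{inj}. Let $\N_0(L)$ be the number of distinct values $\ell(w)\leq L$. Each of them is an integer multiple of a minimal period, and the minimal periods in the horseshoe are bounded below. Therefore $\N_0(L)\leq CL\,\N(L)$, where $\N$ need only count the orbits in the horseshoe. So it is enough to bound $\N_0$ from below.

Let $1\leq n_2\leq n_1\leq N/(1+d)$ be integers, and put
$$k_i=\lceil dn_i\rceil,\qquad Z_i=\lfloor M^{n_i}R(bWb)\rfloor\qquad(i=1,2).$$
The function $W\mapsto R(bWb)$ satisfies (NI) on $\A^N$. By Proposition \ref{ent},
\begin{equation}\label{HZ}
H(Z_i)\geq n_i-o(N).
\end{equation}
By Lemma \ref{share}, each of $\ell_1,\ell_2$ determines $Z_1$ up to a bounded number of choices, and $\ell_3$ does the same for $Z_2$. Moreover, $Z_2$ is a function of $Z_1$.

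If each of two random variables $A,A'$ determines $Z$ up to a bounded number of choices, then submodularity gives
$$H(A,A')\leq H(A,Z)+H(A',Z)-H(Z)\leq H(A)+H(A')-H(Z)+O(1).$$
We apply this to $\ell_1,\ell_2$ with $Z=Z_1$, and then to $(\ell_1,\ell_2),\ell_3$ with $Z=Z_2$. By Lemma \ref{inj},
$$N=H(\ell_1,\ell_2,\ell_3)\leq H(\ell_1)+H(\ell_2)+H(\ell_3)-H(Z_1)-H(Z_2)+O(1).$$

Since $r\leq T$, we have $\ell_1,\ell_2\leq L_1$ and $\ell_3\leq L_2$, where
$$L_1=T(N+dn_1)+O(1),\qquad L_2=T(N+2dn_2)+O(1).$$
The entropy of a random variable is at most the logarithm of the number of its values. Using \eqref{HZ} and $\ln M\geq h_0T$, we obtain
\begin{equation}\label{main}
2\ln\N_0(L_1)+\ln\N_0(L_2)\geq h_0T\,(N+n_1+n_2)-o(N).
\end{equation}
From $H(\ell_1)\geq H(Z_1)-O(1)$ we also get
\begin{equation}\label{one}
\ln\N_0(L_1)\geq h_0T\,n_1-o(N).
\end{equation}

Take $n_1=\lfloor N/(1+d)\rfloor$. Then
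$$L_1=\frac{1+2d}{1+d}\,TN+O(1).$$
As $N$ varies these numbers have bounded gaps, so \eqref{one} gives
\begin{equation}\label{r1}
\underline g\geq\frac{h_0}{1+2d}.
\end{equation}
Next take $n_2=\lfloor n_1/2\rfloor$. Then $L_2=L_1+O(1)$ and $N+n_1+n_2=\frac{5+2d}{2(1+d)}N+O(1)$, so \eqref{main} gives
\begin{equation}\label{r2}
\underline g\geq\frac{5+2d}{6(1+2d)}\,h_0.
\end{equation}
Finally take $n_2=n_1$, and assume, as we may, that $\overline g<\infty$. The left-hand side of \eqref{main} is at most $\overline g\,(2L_1+L_2)+o(N)$. Here
$$2L_1+L_2=\frac{3+7d}{1+d}\,TN+O(1),\qquad N+2n_1=\frac{3+d}{1+d}\,N+O(1),$$
and therefore
\begin{equation}\label{r3}
\overline g\geq\frac{3+d}{3+7d}\,h_0.
\end{equation}

\begin{proof}[Proof of Theorems \ref{t1} and \ref{t2}]
For Theorem \ref{t1} use the horseshoes of Theorem \ref{kat}$(a)$. Every $h_0<h$ and every $d>1$ are then admissible. Letting $h_0\to h$ and $d\to1$ in \eqref{r2} and \eqref{r3} gives the constants $7/18$ and $2/5$.

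For Theorem \ref{t2} use Theorem \ref{kat}$(b)$. A horseshoe in $\Lambda$ has entropy at most $h$ and exponent at least $\chi$. Together with Ruelle's inequality, this shows that every $h_0<h$ and every $d>\min\{1,h/\chi\}$ are admissible. Pass to the limit in \eqref{r1}--\eqref{r3}.
\end{proof}

\section{Growth of the set of continuants}

We now prove Theorem \ref{t3}. The number of words over $\mathcal B$ with continuant at most $Q$ is comparable to $Q^{2\delta}$ (see \cite{He}, \cite{BK}), and these words have length $O(\ln Q)$. Fix $0<\ep<\delta$. It follows that there are arbitrarily large $Q$ for which we can find a set $\A$ of $M=\lceil Q^{2\delta-\ep}\rceil$ words, all of the same length $m$, with continuants in $(Q/2,Q]$.

We regard $\A$ as a new alphabet. For words over $\A$, put
$$R(w)=\ln\langle w\rangle,\qquad \lambda(J)=\langle J\rangle^{-2}.$$
Let $\widetilde w$ denote $w$ written backwards as a word over $\mathcal B$. We use the classical identity
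\begin{equation}\label{cont}
\langle ww'\rangle=\langle w\rangle\langle w'\rangle\bigl(1+[0;\widetilde w]\,[0;w']\bigr),
\end{equation}
with $\langle\emptyset\rangle=1$ and $[0;\emptyset]=0$. The last factor lies in $[1,2]$. Thus $\lambda(J)\leq(Q/2)^{-2|J|}$, and for large $Q$ the function $\lambda$ is a gauge of exponent $\delta$.

To check (NI) on $\A^N$, put
$$x=[0;\widetilde{pJ}],\qquad x'=[0;\widetilde{p'J}],\qquad y=[0;q],\qquad y'=[0;q'].$$
By \eqref{cont},
$$[p,p'|J|q,q']=\ln\frac{(1+xy)(1+x'y')}{(1+x'y)(1+xy')}.$$
The fraction lies in $[1/4,4]$, and its numerator minus its denominator equals $(x-x')(y-y')$. So the modulus of the logarithm is comparable to $|x-x'|\,|y-y'|$. Furthermore, $|x-x'|$ is comparable to $\lambda(J)\,|[0;\widetilde p]-[0;\widetilde{p'}]|$. This gives the upper bound in (NI).

For the lower bound, consider two words over $\mathcal B$ of the same length which first differ in one of their first $m$ places. Their complete quotients at that place differ by at least $1/(1+\max\mathcal B)$. Hence their continued fractions differ by at least a positive constant depending only on $m$ and $\mathcal B$. Applying this to $q,q'$ and to $\widetilde p,\widetilde{p'}$ gives the lower bound.

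By Proposition \ref{ent}, the words of $\A^N$ have at least $M^{N/(1+\delta)-o(N)}$ distinct continuants. By \eqref{cont}, all of them are at most $(2Q)^N$. Given a large $X$, take $N=\lfloor\ln X/\ln(2Q)\rfloor$. We obtain at least $X^{\beta-o(1)}$ distinct continuants in $[1,X]$, where
$$\beta=\frac{2\delta-\ep}{1+\delta}\cdot\frac{\ln Q}{\ln(2Q)}.$$
Since $\ep$ can be taken arbitrarily small and $Q$ arbitrarily large, Theorem \ref{t3} follows. \qed

\setcounter{equation}{0}
\renewcommand{\theequation}{A.\arabic{equation}}
\section*{Appendix}

\noindent{\it Proof of Proposition} \ref{model}.
The flow preserves $\alpha$, and $\alpha$ equals $1$ on the Reeb field. Therefore on $D$ we have
\begin{equation}\label{exact}
P^*\alpha-\alpha=d\tau.
\end{equation}
Since $D$ is transversal to the Reeb field, $d\alpha$ restricts to an area form on $D$. By \eqref{exact} it is preserved by $P$.

Identify $\Lambda_0$ with a full shift having a symbol $0$. This identification is H\"older, and so are the functions $\tau$ and $\psi=\ln\|dP|_{E^s}\|$ on the shift.

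The stable and unstable laminations of a basic set of a smooth surface diffeomorphism extend to $C^1$ foliations of a neighbourhood (see \cite[Chapter 4 and Appendix 1]{PT}). Hence near the fixed point $\overline0$ there is a $C^1$ coordinate square in which the local stable and unstable manifolds of the points of $\Lambda_0$ are coordinate lines. Choose $m_0$ so large that the following hold:
\begin{itemize}
\item sequences with zeros in the places $-m_0,\dots,m_0-1$ lie in this square;
\item two sequences which agree in all places $\geq-m_0$ lie on a common local stable manifold;
\item two sequences which agree in all places $<m_0$ lie on a common local unstable manifold.
\end{itemize}

\medskip
(a) {\it The alphabet.} Let $\nu$ be the ergodic $P$-invariant measure corresponding to the measure of maximal entropy, and let $\bar\tau=\int\tau\,d\nu$. By Abramov's formula, $\nu$ has entropy $h\bar\tau$. Since $P$ preserves area, $\int\psi\,d\nu=-\chi\bar\tau$.

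Fix a small $\ep>0$ and let $m$ be large. By the theorems of Birkhoff and Shannon--McMillan--Breiman, there are $M=\lceil e^{(h\bar\tau-\ep)m}\rceil$ words $v$ of length $m$ whose cylinders contain a point where the averages of $\tau$ and $\psi$ over $m$ steps are within $\ep$ of their integrals. Let $\A$ consist of the corresponding words $0^{m_0}v0^{m_0}$. Then $\A^\Z$ is a subset of $\Lambda_0$, on which the shift is $P^{m+2m_0}$.

Let $r$ be the sum of $\tau$ over these $m+2m_0$ steps. Let $\ln\lambda(J)$ be the sum of $\psi$ over $(m+2m_0)|J|$ steps, starting at $\overline J$. By the H\"older property, the sums of $\tau$ or $\psi$ along a word change by $O(1)$ when the sequence is modified outside that word. This gives the first condition in \eqref{gauge}. For large $m$ it also gives
$$r\leq T:=(\bar\tau+2\ep)m,\qquad \lambda(J)\leq e^{-(\chi\bar\tau-2\ep)m|J|}.$$
If $\ep$ is small, then $\ln M\geq h_0T$. Since $d>h/\chi$, we also have $\lambda(J)\leq M^{-|J|/d}$. Property $(i)$ holds by construction.

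\medskip
(b) {\it The temporal distance.} Let $\gamma$ be an arc of a local stable manifold going from $z'$ to $z$. By \eqref{exact},
$$\sum_{n\geq0}\bigl[\tau(P^nz)-\tau(P^nz')\bigr]=\sum_{n\geq0}\Bigl(\int_{P^{n+1}\gamma}\alpha-\int_{P^n\gamma}\alpha\Bigr)=-\int_\gamma\alpha.$$
For an arc of a local unstable manifold, the corresponding sum over $n<0$ equals $\int_\gamma\alpha$.

The four points $\xi.y$, $\xi'.y$, $\xi'.y'$, $\xi.y'$ are the corners of a coordinate rectangle $\Pi$. In the series for $\Delta$, pair the terms with the same future when $i\geq0$ and those with the same past when $i<0$. The two formulas above and Stokes' theorem give
\begin{equation}\label{area}
|\Delta(\xi,\xi';y,y')|=\Bigl|\oint_{\partial\Pi}\alpha\Bigr|=\Bigl|\int_\Pi d\alpha\Bigr|.
\end{equation}
In our $C^1$ coordinates, the density of $d\alpha$ is continuous and non-vanishing. So \eqref{area} is comparable to the product of the lengths of a stable side and an unstable side of $\Pi$.

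Now replace $\xi,\xi'$ by $\xi J,\xi'J$. The stable side joining $\xi J.y$ and $\xi'J.y$ is the image, under $P^{(m+2m_0)|J|}$, of the stable arc joining $\xi.Jy$ and $\xi'.Jy$. By bounded distortion along stable manifolds, its length is comparable to $\lambda(J)$ times the length of that arc.

The length of that arc is bounded above. It is bounded below when $\xi,\xi'$ end with different letters, since its endpoints then lie in two of finitely many disjoint compact cylinders. In the same way, the length of the unstable side is bounded above, and it is bounded below when $y,y'$ begin with different letters. This proves $(ii)$. \qed

\end{document}
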